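\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\FF{\mathbb F}\def\PP{\mathbb P}\def\WW{\mathbb W}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cE{\mathcal E}\def\cO{\mathcal O}
\def\cS{\mathcal S}\def\cX{\mathcal X}\def\cZ{\mathcal Z}
\def\fm{\mathfrak m}\def\fM{\mathfrak M}\def\fH{\mathfrak H}
\def\Sh{{\rm Sh}}\def\GSpin{{\rm GSpin}}\def\SO{{\rm SO}}\def\Spec{{\rm Spec}}
\def\reg{{\rm reg}}\def\dv{{\rm div}}
\def\tZ{\widetilde Z}\def\oL{\overline\Lambda}

\begin{document}
\title{Torsion-stabilized orthogonal Shimura varieties of level $p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

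\begin{abstract}
Let $p$ be an odd prime. We prove that Shimura varieties of orthogonal type, of any dimension and of any principal level $p^n$ (modulo the center), have log regular models over $\ZZ_{(p)}$, and hence regular models whose closed fiber is supported on an snc divisor. This includes Siegel threefolds, and it implies the same result for unitary groups of signature $(d,1)$ at inert primes. The level structure is encoded by torsion points of a one-dimensional formal group, the formal Brauer group attached to a lattice of twice the rank. The model is constructed in two steps: blowing up the supersingular strata makes it regular, and separating the torsion points makes it toroidal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Wild level structures}

\subsubsection{Modular curves}
The modular curve with Drinfeld level $p^n$ structure is regular by \cite{KM}. Its closed fiber does not have normal crossings at the supersingular points, where all torsion points collide. Temkin recently proposed in \cite{Te} to forbid these collisions by taking the closure of $Y(N)$ in the space of stable curves marked by the $N$-torsion. He proves that for $N=p$ this model is regular with snc boundary, announces the case of a general $N$, and expresses the hope that the method extends to abelian varieties. We obtain such an extension, in all levels, for abelian surfaces and more generally for Shimura varieties of orthogonal type.

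\subsubsection{Higher dimensions}
One can ask whether any Shimura variety has a regular model with normal crossings at a prime dividing the level. For parahoric levels this is a question about local models, see \cite{PZ} and \cite{YZZ}. Levels containing the pro-$p$ radical of a parahoric subgroup are studied in \cite{Yo}, \cite{Ta} and \cite{PR}. For deeper principal levels, regular models are known when the deformation theory is governed by a one-dimensional formal module, \cite{Dr}, \cite{HT}, and for curves and surfaces they exist by general resolution theorems, \cite{CP}. To the best of our knowledge, the question was open already for Siegel threefolds of level $p^2$. The difficulty is that torsion points of a formal group of dimension greater than one are not divisors, and the direct analog of Drinfeld's definition is not flat, \cite{CN}.

\subsubsection{Special cycles}
Madapusi \cite{MP} realizes the Shimura variety of a quadratic lattice $L$ as a special cycle in the Shimura variety of a larger self-dual lattice, and describes an open part of the resulting model. For cycles of codimension one, Terstiege \cite{Ter} and Zhu \cite{Zh} proved that the difference divisors are regular. Our starting point is Artin's observation \cite{Ar} that the obstruction to deforming a line bundle on a K3 surface is a point of the formal Brauer group, which is one-dimensional. It follows that a special cycle carries a finite group of torsion points of this formal group. If the form on $L$ is divisible by $p$ and the larger lattice is the double of $L$, these points turn out to exhaust the $p$-torsion. So we get a full Drinfeld level structure, to which the non-collision principle of \cite{Te} applies.

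\subsubsection{The results}
Let $p$ be odd and let $V$ be any rational quadratic space of signature $(m,2)$ with $m\ge1$. For a lattice $L\subset V$ whose form is divisible by $p$, let $K_L\subset\GSpin(V)(\QQ_p)$ be the discriminant kernel. Modulo the center these groups form a basis of neighborhoods of the identity. In the unramified case they include all groups $\ZZ_p^\times K(p^n)$, where $K(p^n)$ is the principal congruence subgroup.

Our main result, Theorem~\ref{mainth}, states that \emph{the Shimura variety of level $K_L$ has an explicit log regular model over $\ZZ_{(p)}$, and hence a regular model with snc closed fiber, projective over the smooth model of the doubled lattice}. For even $n$ it is also projective over the usual smooth model of hyperspecial level, so it resolves the normalization of the latter in the level $p^n$ cover. Abelian surfaces and unitary groups are treated in Corollaries~\ref{siegel} and \ref{unitary}.

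\begin{rem}
Our levels contain the scalars $1+p\ZZ_p$. This does not change the geometric components of the Shimura variety, but it means that we do not adjoin $p^n$-th roots of unity to the base. We do not claim log smoothness or semistable reduction, which is much harder already for curves, \cite{We}. We also do not treat $p=2$, the cusps, or a modular description of the models.
\end{rem}

\subsection{Overview of the paper}
In \S\ref{sec2} we define three models $\cX\to\tZ\to Z$. In \S\ref{sec3} we construct the formal Brauer group from displays and compute the leading terms of the equations of special divisors. In \S\ref{sec4} we show that $Z$ lies in a small perturbation of a cone over a Deligne--Lusztig variety, whatever the depth of the level. These are the cones found by Ogus \cite{Og2} on the height strata of K3 surfaces. Resolving them shows that $\tZ$ is regular. In \S\ref{sec5} we prove that $\cX$ is log regular and deduce the main results. The appendix contains elementary facts about Frobenius twists of quadratic forms.

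\subsection{Conventions}
We fix an odd prime $p$ and set $k=\overline\FF_p$, $W=W(k)$. Complete local rings at $k$-points are taken after base change to $W$. A flat $\ZZ_{(p)}$-scheme is called \emph{log regular} if it is so for the log structure of the closed fiber, \cite{Ka}. It is an \emph{snc model} if it is regular and the reduced closed fiber is an snc divisor.

Quadratic forms are denoted by $q$, and $\langle x,y\rangle=q(x+y)-q(x)-q(y)$. We write $L_p=L\otimes\ZZ_p$, and $L(c)$ for $L$ with the form $cq$. If $E$ is a quadratic space over $\FF_p$, $B$ is an $\FF_p$-algebra and $t\in E\otimes B$, then $t^{(i)}$ is obtained by raising the coordinates of $t$ to the power $p^i$, and
$$w_0(t)=q(t),\qquad w_i(t)=\langle t,t^{(i)}\rangle\quad(i\ge1).$$
In mixed characteristic $w_i$ denotes any homogeneous lift of this form of degree $p^i+1$. The choice will never matter.

\section{Torsion-stabilized models}\label{sec2}

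\subsection{The model $Z$}

\subsubsection{The level}
Set $r=m+2$ and $G=\GSpin(V)$, and fix a lattice $L\subset V$ with $q(L)\subset p\ZZ$. Let $K_L$ be the group of $g\in G(\QQ_p)$ with unit spinor norm whose image in $\SO(V)$ satisfies $(g-1)L_p^\vee\subset L_p$. Rescaling $q$ by a positive number does not change the Shimura datum. If $L_0$ is self-dual at $p$ and $L=L_0(p^n)$, then $K_L=\ZZ_p^\times K(p^n)$. We take $K=K_LK^p$ with $K^p$ sufficiently small and denote the Shimura variety over $\QQ$ by $\Sh_K$.

\subsubsection{Doubling}\label{doubling}
Diagonalizing $L_p$, one finds a positive definite lattice $\Lambda$ with $\Lambda_p=L_p(-1)$. Let $M$ be the lattice which equals $L\oplus\Lambda$ away from $p$ and satisfies
$$M_p=\{(x,x')\in L_p^\vee\oplus L_p^\vee(-1):\ x-x'\in L_p\}.$$
Then $M_p$ is self-dual and split of rank $2r$, the sublattice $\Lambda$ is primitive, and $K_L=G(\QQ_p)\cap\GSpin(M_p)$.

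Let $\cS=\cS(M)$ be the smooth model over $\ZZ_{(p)}$ of the Shimura variety of $\GSpin(M)$, and let $\cA\to\cS$ be the Kuga--Satake abelian scheme. Isometric embeddings of $\Lambda$ into the special endomorphisms of $\cA$ are classified by a finite unramified $\cS$-scheme $\cZ(\Lambda)$. Its generic fiber is smooth of dimension $m$ and contains $\Sh_K$ as an open and closed subscheme; see \cite{Ki2}, \cite[\S\S4--7]{MP} and \cite[\S4]{AGHM}. Here we assume that $K^p$ is induced from the level of $\cS$. This is harmless, since shrinking $K^p$ replaces the normal models by finite \'etale covers.

\subsubsection{Torsion divisors}
For $0\neq x\in\Lambda_p^\vee/\Lambda_p$ consider the closed subscheme of $\cZ(\Lambda)$ on which the quasi-endomorphism $x$ of $\cA[p^\infty]$ is an endomorphism. In the generic fiber it is open and closed, and it misses $\Sh_K$ because $\Lambda$ is primitive. Let $Z$ be the closure of the complement of all these subschemes in $\cZ(\Lambda)_\QQ$, and let $D_x$ be their restrictions to $Z$. Thus $Z$ is flat of dimension $r-1$, and each $D_x$ is supported on the closed fiber. By Proposition~\ref{formulas}(i) below, $D_x$ is a Cartier divisor.

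\subsection{The models $\tZ$ and $\cX$}

\subsubsection{The supersingular blowup}
Let $\Sigma_1$ be the reduced supersingular locus of $\cZ(\Lambda)\otimes\FF_p$, and let $\Sigma_{j+1}$ be the reduced singular locus of $\Sigma_j$. Blow up successively the strict transforms of $\Sigma_r,\dots,\Sigma_1$. Let $\tZ$ be the strict transform of $Z$, and let $\cE_j$ be the pullbacks to $\tZ$ of the exceptional divisors. The union of the $\cE_j$ is the preimage of $\Sigma_1$.

\subsubsection{Stabilization}
Fix a large integer $\nu$; a bound is given in \S\ref{bound}. Let $\cX$ be the normalized blowup of $\tZ$ along the product of all ideals $\cO(-D')+\cO(-D'')$, where $D'$ and $D''$ are sums of at most $\nu$ of the divisors $D_x$ and $\cE_j$. It is the universal normal model on which these sums are locally totally ordered. We will see that $D_{x-x'}$ is the locus where the torsion points $x$ and $x'$ collide. Ordering these loci is what allows one to separate the points on a semistable model of the formal group, so $\cX$ is an analog of the model of \cite{Te}.

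\section{The formal Brauer group}\label{sec3}

\subsection{The crystal}

\subsubsection{Special endomorphisms}
Fix $s\in\cS(k)$. The crystalline realization of $M$ at $s$ is a self-dual $W$-lattice $H$ of rank $2r$ with a semilinear isometry $\varphi$ of $H[1/p]$, such that $(H,p\varphi)$ is a K3 crystal. The elements of $N=H^{\varphi=1}$ are the special endomorphisms of $\cA_s[p^\infty]$. Either $s$ has finite height $h$, and then $N$ is self-dual of rank $2r-2h$, or $s$ is supersingular of Artin invariant $h$, and then $N$ has rank $2r$ and $N^\vee/N\cong\FF_p^{2h}$; see \cite[\S1.6]{Kz} and \cite[\S3]{Og1}. In both cases $h\ge1$, and $E=N/pN^\vee$ is a non-degenerate quadratic space of dimension $2r-2h$.

Choose \emph{any} elements $y_j\in N$ lifting a basis of $E$. They span a self-dual lattice $N_0$, so $H=(N_0\otimes W)\oplus H'$ and $N=N_0\oplus N'$.

\begin{lem}\label{normalform}
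(i) There is a basis $a_i,b_i$, $0\le i<h$, of $H'$ with $\langle a_i,a_j\rangle=\langle b_i,b_j\rangle=0$ and $\langle a_i,b_j\rangle=\delta_{ij}$ which has the following property. Set $\ell_-=a_0$, $\ell_+=b_0$ and $H_0=\{\ell_-,\ell_+\}^\perp$, and write $\varphi=\psi\circ{\rm diag}(p^{-1},1,p)$ on $W\ell_-\oplus H_0\oplus W\ell_+$. Then $\psi(H)=H$, and $\psi a_i\equiv a_{i+1}$, $\psi b_i\equiv b_{i+1}$ modulo $p$. Here $(a_h,b_h)$ means $(\ell_-,\ell_+)$ in the finite height case and $(\ell_+,\ell_-)$ in the supersingular case.

(ii) In the supersingular case $E$ is non-split, and in particular non-zero, and $c(y)=\langle y,\ell_+\rangle/p$ defines an injective homomorphism $c\colon pN^\vee/pN\to k$.
\end{lem}
\begin{proof}
In the finite height case $H'$ is the sum of the Dieudonn\'e module of the one-dimensional formal group of height $h$ and its dual. Take the standard basis and the dual one.

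Assume that $s$ is supersingular. By \cite[\S3]{Og1}, $N'^\vee/N'$ is non-split for the form $pq$, and there is $\omega\in N'^\vee\otimes W$ such that the vectors $\omega_i=\varphi^i\omega$ with $0\le i<2h$ form a basis, while those with $i<h$ span the Lagrangian subspace $H'/(N'\otimes W)$. We can arrange that $\langle\omega,\omega_i\rangle=0$ for $0\le i<h$ and $p\langle\omega,\omega_h\rangle=1$. Indeed, after scaling $\omega$ these equations hold modulo $p$ for the form $pq$. Each further approximation step amounts to solving an additive system over $k$, whose differential is surjective because $\omega_0,\dots,\omega_h$ are independent.

Set $\ell_+=p\omega_{-1}$, $b_i=\omega_{i-1}$ for $1\le i\le h$, and $\ell_-=b_h$. The image $U$ of $N'\otimes W$ in $H'/p$ is a Lagrangian subspace containing $\ell_+$ and complementary to $b_1,\dots,b_h$. Complete the hyperbolic basis by vectors $a_1,\dots,a_{h-1}$ reducing to $U$. They lie in $N'\otimes W$, which is $\varphi$-stable and also contains $\psi a_0=p\omega_h$. So $\psi a_0,\dots,\psi a_{h-1}$ reduce to the basis of $U$ dual to the vectors $\psi b_i=b_{i+1}$. This proves (i).

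Since $\varphi$ is given by an element of $\SO(M)(W[1/p])$, the discriminants of $N$ and $M_p$ agree. As $M_p$ is split and $N'^\vee/N'$ is not, $E$ is non-split. Finally, $pN^\vee/pN=N'/pN'$ and $c(y)=\langle y,\omega_{-1}\rangle$. If $y\in N'$ and $c(y)=0$, then all $\langle y,\omega_i\rangle$ are divisible by $p$, and hence $y\in pN'$.
\end{proof}

\subsection{Obstructions}

\subsubsection{The display}
For $\theta\in H_0$ let $u_\theta$ be the isometry which fixes $\ell_-$, sends $z\in H_0$ to $z-\langle\theta,z\rangle\ell_-$, and sends $\ell_+$ to $\ell_++\theta-q(\theta)\ell_-$. By \cite[\S1.5 and 2.3.5]{Ki2}, the complete local ring $(R,\fm)$ of $\cS$ at $s$ is $W[[\xi,\eta,t]]$, where the variables are the coordinates of the universal vector
$$\theta=\sum_{0<i<h}(\xi_ia_i+\eta_ib_i)+t,\qquad t\in N_0\otimes R,\qquad t_j=\langle t,y_j\rangle .$$
For the Frobenius lift raising the variables to the $p$-th power, the crystal over $R$ is $H\otimes R$ with the constant filtration and the Frobenius $u_\theta\circ\varphi$.

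Let $B$ be a local Artin $R$-algebra with residue field $k$, and let $\WW=W\oplus\widehat W(\fm_B)$ be its Zink ring, with operators $\mathsf F,\mathsf V$. Dieudonn\'e displays classify $p$-divisible groups over $B$ by \cite{Zi1}, and the display is the value of the crystal on $\WW$ by \cite{La}. So it is obtained by replacing the variables with their Teichm\"uller lifts, which we indicate by $[\theta]$. Set
\begin{gather*}
P=H\otimes\WW,\qquad Q=\mathsf V(\WW)\ell_-\oplus(H_0\otimes\WW)\oplus\WW\ell_+,\\
\Phi\bigl(\mathsf V(\alpha)\ell_-+z+\beta\ell_+\bigr)=u_{[\theta]}\bigl(\alpha\,\psi\ell_-+(\psi\otimes\mathsf F)z+p\mathsf F(\beta)\,\psi\ell_+\bigr).
\end{gather*}
The module $P$ is a direct summand of the module of linear endomorphisms of the display, compatibly with all structures, \cite[\S1]{MP}. Its submodule $Q$ consists of the elements preserving the filtration, and $\Phi$ is conjugation by the divided Frobenius. Therefore $y\in N$ deforms to $B$ if and only if it lifts to a $\Phi$-fixed element of $Q$.

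\subsubsection{The formal group}
The following is a variant of Zink's construction in \cite{Zi2}. Let $\widehat P$ and $\widehat Q$ be the kernels of the reduction from $B$ to $k$.

\begin{lem}\label{coker}
Any element of $\widehat P$ is uniquely of the form $[T]\ell_-+(1-\Phi)\upsilon$ with $T\in\fm_B$ and $\upsilon\in\widehat Q$.
\end{lem}
\begin{proof}
By induction on the length it suffices to prove this with $\fm_B$ replaced by an ideal $\mathfrak a$ killed by $\fm_B$. On $\widehat W(\mathfrak a)=\bigoplus_i\mathsf V^i[\mathfrak a]$ the operator $\mathsf F$ vanishes, and $\WW$ preserves each summand. So the components along $H_0$ and $\ell_+$ determine $z$ and $\beta$ in terms of $\alpha$. The component along $\ell_-$ is $[T]+\mathsf V\alpha-\gamma\alpha$ for a fixed $\gamma\in\WW$. It takes each value exactly once, as one sees by descending induction on $i$.
\end{proof}

Thus $\cB(B)=\widehat P/(1-\Phi)\widehat Q$ is a one-dimensional formal group over $R$ with coordinate $T$. We call it the \emph{formal Brauer group}. For $y\in N$ and any lift $\upsilon\in Q$, the class of $(1-\Phi)\upsilon$ depends only on $y$. In the limit we obtain a homomorphism $N\to\cB(R)$, and we denote the coordinate of the image of $y$ by $f_y\in\fm$.

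\subsubsection{Leading terms}
Set $v_0=-p$ and $v_i=\eta_i$ for $0<i<h$. In the finite height case set $v_h=-1$. In the supersingular case set $v_{h+i}=w_i(t)$ for $i\ge0$, and let $J\subset\fm$ be the ideal generated by all $v_i$.

\begin{prop}\label{formulas}
(i) The locus to which $y\in N$ deforms is given by $f_y=0$, and $f_{y_j}=t_j$.

(ii) In the finite height case $[p](T)\equiv-v_iT^{p^i}$ modulo $(v_0,\dots,v_{i-1},T^{p^i+1})$ for $i\le h$. In the supersingular case the coefficients of $[p](T)$ lie in $J$, and the same congruence holds for all $i$ after adding $\fm J$ to the ideal.

(iii) If $s$ is supersingular and $y\in pN^\vee$, then $f_y\equiv\sum_{i\ge0}v_i\,c(y)^{p^i}$ modulo $\fm J$.

(iv) If $s$ is supersingular, the supersingular locus of $\Spec(R/p)$ is the set $V(J)$.
\end{prop}
\begin{proof}
The first claim of (i) holds by construction, and the second one because $(1-\Phi)y_j=[t_j]\ell_-$.

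For the rest, let $\upsilon\in Q$ be such that $(1-\Phi)\upsilon$ is a multiple of $\ell_-$, and take zeroth Witt components modulo $p$. Let $f$ be the resulting coefficient of $(1-\Phi)\upsilon$, let $\sum(\alpha_ia_i+\beta_ib_i)+z$ be the $H_0$-part of $\upsilon$, with $z$ along $N_0$, and let $\alpha$ be the component of the vector whose Verschiebung is the $\ell_-$-part of $\upsilon$. Set $\alpha'_1=\alpha$, $\beta'_1=0$, $\alpha'_{i+1}=\alpha_i^p$ and $\beta'_{i+1}=\beta_i^p$. Let $(\gamma_-,\gamma_+)$ be $(\alpha'_h,\beta'_h)$ in the finite height case and $(\beta'_h,\alpha'_h)$ in the supersingular one. By Lemma~\ref{normalform},
\begin{gather}
\alpha_i=\alpha'_i+\gamma_+\xi_i,\qquad\beta_i=\beta'_i+\gamma_+\eta_i,\qquad z=z^{(1)}+\gamma_+t,\label{sys}\\
f=-\gamma_-+\sum_{0<i<h}(\eta_i\alpha'_i+\xi_i\beta_i)+\langle t,z^{(1)}\rangle+\gamma_+q(t).\notag
\end{gather}
Assume that $z$ and the $\beta_i$ vanish at the closed point. Then $z=\sum_{i\ge0}\gamma_+^{p^i}t^{(i)}$. In the finite height case $\beta_i=\gamma_+=0$ by Nakayama's lemma. In the supersingular case $\beta_i\in(\eta)$ and $\alpha'_i\equiv\alpha^{p^{i-1}}$ modulo $(\xi)$. Therefore
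\begin{equation}\label{lead}
f\equiv\sum_{i\ge1}v_i\,\alpha^{p^{i-1}},
\end{equation}
modulo $p$ in the first case and modulo $(p)+\fm J$ in the second one.

(ii) Over $R[[T]]$ take $\upsilon\in\widehat Q$ with $(1-\Phi)\upsilon=\bigl([\,[p](T)\,]-p[T]\bigr)\ell_-$. Modulo $(p,T^{p+1})$ we have $p[T]=\mathsf V[T^p]$, and $\mathsf F$ kills the Witt vectors of the ideal $(T^p)$. So $\upsilon$ is the sum of $\upsilon_0=-\mathsf V[T^p]\ell_-$ and the components of $\Phi\upsilon_0$ along $H_0$ and $\ell_+$. Thus $\alpha\equiv-T^p$, and the claim follows from (\ref{lead}).

(iii) By Lemma~\ref{coker}, $y$ has a lift with $(1-\Phi)\upsilon=[f_y]\ell_-$. The $\ell_-$-coefficient of $y$ is $a=\langle y,\ell_+\rangle$. Write $a=\mathsf V\tilde\alpha$ in $W$; then $\alpha\equiv c(y)^p$ modulo $\fm$. So (\ref{lead}) proves the formula up to a multiple of $p$, and it remains to check it in the quotient $W/p^2$ of $R$ given by $\theta=0$. Since $p>2$, a computation of ghost components shows that the image of $a$ in the Zink ring of $W/p^2$ is $[a]+\mathsf V\tilde\alpha$. Hence $\upsilon=y-[a]\ell_-$ lies in $Q$ and $\Phi\upsilon=y$. This gives $f_y=-a=v_0c(y)$, as required.

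(iv) This is essentially in \cite{Og2}, but here is a direct argument. At a geometric point $s'$ of $\Spec(R/p)$, the equations (\ref{sys}) and $f=0$ define an intrinsic subgroup scheme of the de Rham realization of $M$. It consists of the vectors lying in the middle steps of the Hodge and conjugate filtrations, whose classes in the two middle graded pieces correspond under the Cartier isomorphism. Near the origin, (\ref{sys}) has a unique solution in power series in $\alpha$. So this group has positive dimension if and only if the series $f(\alpha)$ vanishes at $s'$. By (\ref{lead}) and Nakayama's lemma this means that $s'\in V(J)$. On the other hand, computing with the normal form of $s'$ itself and $\theta=0$, we get $f=0$ if $s'$ is supersingular and $f=-\alpha^{p^{h'-1}}$ if $s'$ has finite height $h'$.
\end{proof}

\section{Local structure of $Z$ and $\tZ$}\label{sec4}

\subsection{The Drinfeld structure}

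\subsubsection{Torsion points}
Let $\cO$ be the complete local ring of $Z$ at a $k$-point over $s$. It is a $W$-flat quotient of $R$ of dimension $r-1$, and we have an embedding $\Lambda_p\subset N$. Set
$$\Gamma=(\Lambda_p[1/p]\cap N)/\Lambda_p\ \subset\ \Lambda_p^\vee/\Lambda_p.$$
The divisor $D_x$ passes through our point if and only if $x\in\Gamma$, and then its equation is $f_x$. Thus we obtain a homomorphism $\Gamma\to\cB(\cO)$ such that $f_x$ divides a power of $p$ for $x\ne0$. The elements $f_x$ with $x\in\Gamma[p]$ are roots of $[p](T)$ whose differences are not zero divisors. Hence
\begin{equation}\label{drinfeld}
D(T)=\prod_{x\in\Gamma[p]}(T-f_x)\quad\text{divides}\quad[p](T)\quad\text{in }\cO[[T]].
\end{equation}

\subsubsection{Adapted bases}
Let $\oL$ be the image of $\Lambda_p$ in $E$. It is totally isotropic because $p$ divides the form on $\Lambda$. Set
$$r_0=\dim\Gamma[p],\qquad\rho=\dim\frac{\Lambda_p\cap pN^\vee}{\Lambda_p\cap pN},\qquad r_1=\dim\oL,\qquad 2e=\dim\oL^\perp/\oL.$$
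Then $r_0+\rho+r_1=r$ and $e=r-h-r_1$, so
\begin{equation}\label{count}
r_0+\rho=h+e.
\end{equation}
This equality is the reason for doubling the lattice.

We always choose the $y_j$ as follows. The first $r_1$ lie in $\Lambda_p$ and lift a basis of $\oL$. The next $2e$ lift a basis of $\oL^\perp/\oL$, and the last $r_1$ lift a basis of $E/\oL^\perp$. The corresponding coordinates $t_j$ will be called \emph{initial}, \emph{middle} and \emph{final}. The initial ones vanish in $\cO$, and modulo them and $p$ the forms $w_i$ depend only on the middle ones. Let $\Gamma'\supset p\Gamma$ be the kernel of $\Gamma\to E/\oL^\perp$.

\begin{lem}\label{finiteheight}
If $s$ has finite height, then $\cO$ is regular, with parameters $\xi_i$ and the final coordinates. In addition, $\Gamma'=p\Gamma$ and $[p](T)/D(T)$ is a unit.
\end{lem}
\begin{proof}
Here $\rho=0$, and $r_0\le h$ by (\ref{drinfeld}). So (\ref{count}) gives $r_0=h$ and $e=0$, which implies the last two claims. It follows that the coefficient of $T^{p^i}$ in $[p](T)$ lies in $\fm^{p^h-p^i}\cO\subset\fm^2\cO$ for $i<h$. By Proposition~\ref{formulas}(ii), $v_0,\dots,v_{h-1}\in\fm^2\cO$. Thus $\fm\cO$ is generated by the listed elements, and their number is $(h-1)+(r-h)=\dim\cO$.
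\end{proof}

\begin{lem}\label{supersing}
If $s$ is supersingular, then $e\ge1$ and the following holds in $\cO$:

(i) $v_i=c_iw_e$ for $i<h+e$ and some $c_i\in R$, and $J\cO=(w_e)$.

(ii) $[p](T)$ is the product of $w_eD(T)$ and a unit.

(iii) $f_x$ divides $w_e$ for any $x\in\Gamma'\setminus p\Gamma$.
\end{lem}
\begin{proof}
The space $\oL^\perp/\oL$ is non-split by Lemma~\ref{normalform}(ii), so $e\ge1$. Set $g=h+e$ and work modulo the initial coordinates. By Corollary~\ref{idealcor}, $v_i\in\fm J$ for $i>g$, so $J$ is generated by $v_0,\dots,v_g=w_e$.

(i) We produce $g$ linear relations between these generators in $\cO$. Lift $D(T)$ to a monic polynomial over $R$. It is congruent to $T^{p^{r_0}}$ modulo $\fm$. So the Weierstrass remainder of $[p](T)$ is congruent modulo $\fm J$ to the truncation of $[p](T)$ in degrees below $p^{r_0}$. This remainder vanishes in $\cO$ by (\ref{drinfeld}). By Proposition~\ref{formulas}(ii), its coefficients give $r_0$ relations which modulo $\fm$ form an invertible triangular system in $v_0,\dots,v_{r_0-1}$.

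Next, the group $C=c(\Lambda_p\cap pN^\vee)\subset k$ has order $p^\rho$. By Proposition~\ref{formulas}(iii), a basis $\kappa_1,\dots,\kappa_\rho$ of $C$ gives $\rho$ relations whose coefficients modulo $\fm$ are $\kappa_j^{p^i}$. By (\ref{count}) the Moore matrix $(\kappa_j^{p^i})_{r_0\le i<g}$ is square, and it is invertible. So all $g$ relations together can be solved for $v_0,\dots,v_{g-1}$.

(ii) Note that $w_e$ divides $p$, so it is not a zero divisor. Let $\bar c_i\in k$ be the residues, with $\bar c_g=1$, and let $\Pi(X)=\sum_{i\le g}\bar c_iX^{p^i}$. The relations say that $\bar c_i=0$ for $i<r_0$ and that $\Pi$ vanishes on $C$. Comparing degrees, we get
$$\Pi(X)=\prod_{\kappa\in C}(X-\kappa)^{p^{r_0}}.$$
In particular $\bar c_{r_0}\ne0$, so the series $[p](T)/w_e$ has Weierstrass degree $p^{r_0}$. It is divisible by $D(T)$ for the same reason as in (\ref{drinfeld}), and hence the quotient is a unit.

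(iii) Represent $x$ by an element of $N$. If its image lies in $\oL$, we may assume that $x\in pN^\vee$. Then $c(x)\notin C$ because $x\notin p\Gamma$, so $f_x/w_e$ has the non-zero residue $\Pi(c(x))$.

Otherwise the image lies in $\oL^\perp\setminus\oL$, and we can choose the basis so that $f_x$ is a middle coordinate. This does not change the ideal $(w_e)$, which by (ii) is generated by the coefficients of $[p](T)$. By Corollary~\ref{idealcor}, $w_e\in(f_x)+\fm J$. Since $J\cO=(w_e)$, this gives $w_e\in f_x\cO$.
\end{proof}

\subsection{Resolution}

\subsubsection{Perturbed cones}
Let $E$ now be any non-split quadratic space over $\FF_p$ of dimension $2e$. Let $A$ be a regular local $W$-algebra with residue field $k$ and regular parameters $t_1,\dots,t_{2e},x_1,\dots,x_l$, where $t$ is viewed as a vector of a lift of $E$. Assume that $p\in(w_0(t),\dots,w_e(t))$. A \emph{perturbed cone of rank $e$} is a subscheme of $\Spec(A)$ given by equations
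$$w_i(t)=c_iw_e(t),\qquad 0\le i<e,\quad c_i\in A.$$
For $1\le j\le e$, let $C_j$ be the union of the subschemes $\{p=0,\ t\in U\}$ over all totally isotropic $U\subset E$ of dimension $e-j$. Each of these subschemes is cut out by lifts of the linear equations of $U$ alone, by the assumption on $p$. So it is regular, and $C_{j+1}$ is the singular locus of $C_j$.

\begin{lem}\label{cones}
Blow up successively the strict transforms of $C_e,\dots,C_1$. Consider a closed point of the strict transform of the perturbed cone. Locally at this point, the strict transform is contained in a regular subscheme of dimension $e+l$. On this subscheme $x_1,\dots,x_l$ and the equations of the exceptional divisors through the point are part of a regular family of parameters.
\end{lem}
\begin{proof}
We use induction on $e$. The first center is given by $t=0$. Let $(A_1,\fm_1)$ be the local ring of the blowup at a point $t^\circ\in\PP(E)(k)$, and write $t=\varepsilon\tau$, where $\varepsilon$ defines the exceptional divisor. On the strict transform we have
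\begin{equation}\label{strict}
w_i(\tau)=c_i\,\varepsilon^{p^e-p^i}w_e(\tau),\qquad 0\le i<e.
\end{equation}
So $w_i(t^\circ)=0$ for $i<e$, and the twists $t^{\circ(0)},\dots,t^{\circ(e-1)}$ span a totally isotropic subspace.

Assume that these twists are independent. Then so are the differentials $\langle\,\cdot\,,t^{\circ(i)}\rangle$ of the $w_i$ on $\PP(E)$. Hence (\ref{strict}) defines a regular subscheme as required. No later center passes through $t^\circ$, because totally isotropic subspaces of $E$ have dimension less than $e$.

Otherwise the twists span $U\otimes k$ for a totally isotropic $U\subset E$ of dimension $d$, where $0<d<e$. Write $\tau=(a,t',b)$ as in Lemma~\ref{moore}. The space $E'=U^\perp/U$ is non-split of dimension $2e'$, where $e'=e-d$. Set
$$J'=(b,w_0(t'),\dots,w_{e'}(t')).$$
All $w_i(\tau)$ lie in $J'+pA_1$ by Corollary~\ref{idealcor}, and $p$ lies in the ideal generated by the $\varepsilon w_i(\tau)$. So $p\in\fm_1J'$, and the congruences of Lemma~\ref{moore} hold in $A_1$ modulo $\fm_1J'$. The right hand sides of (\ref{strict}) also lie in $\fm_1J'$. By that lemma, the $d+e'$ equations (\ref{strict}) can be solved in the form
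$$b_j=c''_jw_{e'}(t')\quad(1\le j\le d),\qquad w_i(t')=c'_iw_{e'}(t')\quad(0\le i<e').$$
The first group of equations defines a regular quotient $A'$ of $A_1$. Its parameters are $t',\varepsilon,x$ and $d-1$ further elements. The second group defines a perturbed cone of rank $e'$ in $\Spec(A')$, with $l'=l+d$. The components of the later centers through $t^\circ$ correspond to isotropic subspaces containing $U$, so these centers are the subschemes $C_{e'},\dots,C_1$ of the new cone. Since $e'+l'=e+l$, we conclude by induction.
\end{proof}

\subsubsection{The regular model}
We can now summarize the local structure of $\tZ$.

\begin{prop}\label{regular}
The scheme $\tZ$ is regular. In a neighborhood of any closed point of its closed fiber the following holds:

(i) If $x_1,\dots,x_a\in\Gamma$ lift a basis of $\Gamma/\Gamma'$, then $\sum\cE_j+\sum D_{x_i}$ is an snc divisor.

(ii) If $x\in\Gamma'\setminus p\Gamma$, then $D_x$ is a combination of the $\cE_j$ and $D_x\le\dv(p)$.

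(iii) There is an effective combination $\Delta$ of the $\cE_j$ such that
$$\dv(p)=\Delta+\sum_{0\ne x'\in\Gamma[p]}D_{x'},\qquad D_{px}=\Delta+\sum_{x'\in\Gamma[p]}D_{x+x'}\quad(x\in\Gamma,\ px\ne0).$$
\end{prop}
\begin{proof}
All claims can be checked after completion. Choose the basis so that the $f_{x_i}$ are among the final coordinates. Over a point of finite height $\tZ=Z$, and we apply Lemma~\ref{finiteheight} with $\Delta=0$.

Over a supersingular point, let $A$ be the quotient of $R$ by the initial coordinates and the elements $v_i-c_iw_e$ with $i<h$. It is regular, and its parameters are the $\xi_i$ and the middle and final coordinates. By Lemma~\ref{supersing}(i), $\Spec(\cO)$ is a closed subscheme of a perturbed cone in $\Spec(A)$ with $e+l=e+(h-1)+r_1=r-1$.

By Proposition~\ref{formulas}, the set $\Sigma_1$ is cut out in $\Spec(R)$ by $J$ and the initial coordinates. So $\Sigma_1=C_1$ by Lemma~\ref{ideal}, and then $\Sigma_j=C_j$ for all $j$. By Lemma~\ref{cones}, the complete local ring of $\tZ$ is a quotient of a regular local ring of dimension $r-1$. It has dimension $r-1$ itself, so it equals that ring. This proves regularity and (i).

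The divisor $\Delta=\dv(w_e)$ is supported on the preimage of $\Sigma_1$, so it is a combination of the $\cE_j$. Now (ii) follows from Lemma~\ref{supersing}(iii). To get (iii), differentiate the factorization of $[p](T)$ at $0$ and evaluate it at $f_x$.
\end{proof}

\begin{rem}
Take a modular curve of level $p$ and a supersingular point with $e=1$, $\Gamma=\ZZ/p\ZZ$ and $\Gamma'=0$. Then $w_1$ vanishes to order $p+1$ along the exceptional divisor, and (iii) reads $(p)=(\varepsilon^{p+1}f_x^{p-1})$. This agrees with the formula $(p)=(\pi_0^{p^2-1}\pi_1^{p-1})$ of \cite{Te} after dividing by the scalars $\FF_p^\times$.
\end{rem}

\section{Main results}\label{sec5}

\subsection{Log regularity}

\subsubsection{The choice of $\nu$}\label{bound}
Choose $d_0\ge1$ which bounds the sum of the coefficients of any local effective combination of the $\cE_j$ that is at most $\dv(p)$. Set $d_i=d_0+p^rd_{i-1}$. We take $\nu\ge d_i$ for all $i$ with $p^i\le|\Lambda_p^\vee/\Lambda_p|$.

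\begin{lem}\label{logreg}
The scheme $\cX$ is log regular.
\end{lem}
\begin{proof}
Fix a closed point $\mathfrak x$ of the closed fiber and work over a neighborhood of its image in $\tZ$. The divisors $D_x$ are totally ordered at $\mathfrak x$, and $D_{x+x'}\supset D_x\cap D_{x'}$. This gives a filtration by subgroups $\Gamma=\Gamma_0\supsetneq\Gamma_1\supsetneq\dots\supsetneq0$ such that at $\mathfrak x$ the divisor $D_x$ is constant on $\Gamma_i\setminus\Gamma_{i+1}$ and increases with $i$. Choose $x_1,\dots,x_a$ lifting a basis of $\Gamma/\Gamma'$ so that, for each $i$, those lying in $\Gamma_i$ span the image of $\Gamma_i$.

By a \emph{monomial} we mean an effective combination of the $\cE_j$ and $D_{x_j}$. Let $Y\to\tZ$ be the normalized blowup which orders the monomials of degree at most $\nu$. By Proposition~\ref{regular}(i) it is a log blowup of an snc pair, and hence it is log regular for the boundary given by these divisors, \cite{Ka}, \cite{Ni}. The morphism $\cX\to\tZ$ factors through $Y$. Let $\mathfrak y$ be the image of $\mathfrak x$.

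We claim that for $x\in\Gamma_i\setminus\Gamma_{i+1}$ the divisor $D_x$ coincides at $\mathfrak y$ with a monomial of degree at most $d_i$. Use induction on $i$. Elements of $p\Gamma_i$ can be dropped from any generating set of $\Gamma_i$. So $\Gamma_i$ is generated by elements of three kinds:
\begin{itemize}
\item[(a)] some of the $x_j$;
\item[(b)] elements of $\Gamma'\setminus p\Gamma$;
\item[(c)] elements $px$ such that $x+\Gamma[p]$ is disjoint from $\Gamma_i$.
\end{itemize}
Their divisors are monomials of degree at most $d_i$ at $\mathfrak y$. For (b) this is Proposition~\ref{regular}(ii), and for (c) it follows from Proposition~\ref{regular}(iii) and the induction assumption. These monomials are totally ordered at $\mathfrak y$; let $D$ be the smallest one. Then $D_x-D$ is effective at $\mathfrak y$ for all non-zero $x\in\Gamma_i$. If $x\notin\Gamma_{i+1}$, this difference is trivial at $\mathfrak x$, and hence at $\mathfrak y$. This proves the claim.

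So all ideals defining $\cX$ are monomial near $\mathfrak y$, and near $\mathfrak x$ the morphism $\cX\to Y$ is a log blowup. Finally, $\dv(p)$ is a monomial by Proposition~\ref{regular}(iii), and every monomial is supported on the closed fiber. Thus the boundary is exactly the closed fiber.
\end{proof}

\subsection{Extension of isogenies}
To compare our models with those of hyperspecial level, we have to change the lattice $M$. Let $y\in\Lambda$ be primitive in $M_p$ with $p^2\mid q(y)$, and consider the neighbor lattice
$$M'=\ZZ\,y/p+\{x\in M:\ p\mid\langle x,y\rangle\}.$$
It is self-dual at $p$ and stable under $K$.

\begin{lem}\label{neighbor}
Let $Y$ be a normal flat $\ZZ_{(p)}$-scheme of finite type with generic fiber $\Sh_K$. If $\Sh_K\to\cS(M)$ extends to $Y$, then so does $\Sh_K\to\cS(M')$.
\end{lem}
\begin{proof}
The Tate module of $\cA$ is the Clifford algebra $\mathcal C$ of $M_p$, and the lattice $\mathcal C+p^{-1}y\,\mathcal C$ is stable under the Clifford algebra of $M'_p$. So $\cS(M')$ is finite over a Siegel moduli scheme, and the resulting abelian scheme over $\Sh_K$ is $\cA/y\cA[p]$. Good reduction is invariant under isogenies, so the closure of the graph in $Y\times\cS(M')$ is proper over $Y$. By Zariski's main theorem it suffices to show that its fibers are finite. For this, fix a $k$-point of $Y$ and lift it to the ring of integers of a finite extension of $W[1/p]$. We will show that the closed fiber of the schematic closure of the generic fiber of $y\cA[p]$ does not depend on the lift.

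We use Kisin modules over $W[[u]]$, see \cite[\S2.3]{Ki1} and \cite[\S\S1.2, 1.4]{Ki2}. Let $\fM$ be the module of $\cA[p^\infty]$ and let $\fH\subset{\rm End}(\fM)$ be that of $M_p$. Up to a Frobenius twist, their reductions modulo $u$ are the Dieudonn\'e module of the $k$-point and $H$. Write $y=u^jy_0$ in $\fH/p$ with $y_0$ primitive. Since $y_0$ is isotropic and $\fH$ is self-dual, the Clifford relations show that $y_0(\fM/p)$ is a direct summand. It is the saturation of $y(\fM/p)$, so it corresponds to the schematic closure. It remains to show that the line spanned by $y_0$ modulo $u$ does not depend on the lift.

The case $j=0$ occurs if and only if $y\notin pH$, and then the line is spanned by $y$. Assume that $j>0$, and let $\mathsf E(u)$ be the Eisenstein polynomial, of degree $\delta$. The map $\mathsf E\varphi$ is integral on $\fH$. It has rank one modulo $\mathsf E$, and modulo $(p,u)$ its image corresponds to the line $p\varphi(H)$ of $H/p$. Hence its image modulo $(p,u^\delta)$ spans a direct summand of rank one. From $\varphi y=y$ we get $\mathsf E\varphi(y_0)=u^{\delta-(p-1)j}y_0$. The exponent is less than $\delta$, so $y_0$ modulo $u$ lies in this line.
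\end{proof}

\subsection{Main theorem}
Let $\cX^\reg\to\cX$ be the functorial resolution of a log regular scheme, \cite[\S3.4]{IT}. We denote by a subscript $K$ the union of the connected components whose generic fiber is $\Sh_K$.

\begin{theor}\label{mainth}
Let $p$ be an odd prime, let $L$ be a lattice of signature $(m,2)$ with $q(L)\subset p\ZZ$, and let $K=K_LK^p$ with $K^p$ sufficiently small. Then $\cX_K^\reg\to\cX_K\to\tZ_K$ are flat models of $\Sh_K$ over $\ZZ_{(p)}$ which are projective over $\cS$, and:

(i) $\tZ_K$ is regular.

(ii) $\cX_K$ is log regular, and $\cX_K^\reg$ is an snc model.

(iii) Assume that $L$ is contained with $p$-power index in a lattice $L_0$ which is self-dual at $p$. Then $\Sh_K\to\cS(L_0)$ extends to a projective morphism on each of the three models. This applies to $L=p^aL_0$, that is, to the level $\ZZ_p^\times K(p^{2a})$.
\end{theor}
\begin{proof}
The models are obtained from a finite $\cS$-scheme by normalizations and by blowups with centers in the closed fiber. Claims (i) and (ii) are Proposition~\ref{regular} and Lemma~\ref{logreg}.

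For (iii), connect $L$ to $L_0$ by a chain of inclusions of index $p$, and take the corresponding chain from $\Lambda$ to a lattice $\Lambda_0$. By the formula in \S\ref{doubling}, consecutive doubles are neighbors along $y=py'$, where $y'$ is the vector added to the second lattice. The last double is $L_0\oplus\Lambda_0$. So Lemma~\ref{neighbor} gives a morphism $\tZ_K\to\cS(L_0\oplus\Lambda_0)$. It lifts to the finite scheme $\cS(L_0)$ over the target because $\tZ_K$ is normal. The lift is quasi-projective, and it is proper because good reduction is invariant under isogenies.
\end{proof}

\subsection{Applications}

\subsubsection{Abelian surfaces}
Let $\cA_2(N)$ be the moduli scheme over $\ZZ_{(p)}$ of principally polarized abelian surfaces with level $N$ structure, where $N$ is prime to $p$ and sufficiently divisible. Let $A_n\to\cA_2(N)_\QQ$ classify level $p^n$ structures up to the scalars $1+p\ZZ$. The geometric components of $A_n$ are the classical Siegel threefolds $\Gamma(p^nN)\backslash\mathbb H_2$.

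\begin{cor}\label{siegel}
For any odd $p$ and any $n\ge1$, the variety $A_n$ has an snc model which is projective over $\cS$. For even $n$ this model is projective over $\cA_2(N)$. In particular, the universal abelian surface extends to it, and it resolves the normalization of $\cA_2(N)$ in $A_n$.
\end{cor}
\begin{proof}
Apply the theorem to $\GSpin(3,2)={\rm GSp}_4$ and $L=L_0(p^n)$. The cover $A_n\to\Sh_K$ is cyclic of degree $p-1$. By Abhyankar's lemma the normalization of $\cX^\reg_K$ in $A_n$ is log regular, and we resolve it by \cite[\S3.4]{IT}.
\end{proof}

\subsubsection{Unitary groups}
Let $F$ be an imaginary quadratic field in which $p$ is inert. Let $L$ be a Hermitian $\cO_F$-lattice of signature $(d,1)$ whose form is divisible by $p$, viewed as a quadratic lattice of signature $(2d,2)$. Let $G_1\subset\GSpin(V)$ be the preimage of ${\rm U}(V)$, and let $\Sh_1$ be its Shimura variety over $F$ of level $K\cap G_1$. For $L=L_0(p^n)$ this is the principal level $p^n$ of the unitary group. By \cite[2.1.2]{Ki2} we can choose $K^p$ so that $\Sh_1\to\Sh_K\otimes F$ is a closed immersion.

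\begin{cor}\label{unitary}
The normalization $Y$ of the closure of $\Sh_1$ in $\cX^\reg_K\otimes\cO_F$ is an snc model of $\Sh_1$.
\end{cor}
\begin{proof}
Let $\zeta\in F_p$ be a root of unity of order $p+1$. It acts by isometries on $L_p$ and $\Lambda_p$, and hence on $M_p$. A lift to $\GSpin(M_p)$ commutes with the connected group $G_1$. So it defines an automorphism of $\cA[p^\infty]$ over $\Sh_1$, which extends to $Y$ by Tate's theorem. At a $k$-point of $Y$ this automorphism preserves the crystalline tensors. It therefore acts on $R$, see \cite{HP}, with order dividing $p+1$, and the map from the completion of $Y$ is invariant.

The action preserves $\Lambda_p\subset N$. So it preserves $Z$ and the $\Sigma_j$, permutes the $D_x$, and lifts to the complete local ring $B$ of $\cX^\reg$ at the image of our point. Since the order is prime to $p$, the fixed locus in $\Spec(B)$ is regular, and hence irreducible. It contains the branch of the closure of $\Sh_1$ under consideration. At a point of $\Sh_1$ the tangent space of $\Sh_K$ is ${\rm Hom}({\rm Fil}^1,{\rm Fil}^0/{\rm Fil}^1)$ for the de Rham realization of $V$. Its invariant part has dimension $d$ because $\zeta\ne\bar\zeta$. So the branch is the whole fixed locus, and $Y$ is regular.

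The action permutes the boundary components in $\Spec(B)$. The stabilizer of a component acts trivially on its conormal line, since otherwise the fixed locus would lie in the closed fiber. Hence the equations of representatives of the orbits are independent in the coinvariants of $\fm_B/\fm_B^2$, which form the cotangent space of $Y$. Components in one orbit have the same restriction to $Y$, so the reduced closed fiber of $Y$ is snc.
\end{proof}

\appendix

\section{Frobenius twists of quadratic forms}
Let $E$ be a non-degenerate quadratic space over $\FF_p$. We recall the standard property of Moore matrices. Let $t$ be a vector over a field, and let $U\subset E$ be the smallest $\FF_p$-subspace whose base change contains $t$. Then any $\dim U$ consecutive twists $t^{(i)}$ form a basis of this base change.

\subsection{Expansion along an isotropic subspace}
Let $U\subset E$ be totally isotropic of dimension $d$, and choose a Witt decomposition $E=U\oplus E'\oplus U^*$. Let $(B,\fm)$ be a local $\FF_p$-algebra. Let $\tau=(a,t',b)\in E\otimes B$ be a vector whose residue lies in $U$ and in no smaller $\FF_p$-subspace. Let $J'$ be the ideal generated by the coordinates of $b$ and all $w_i(t')$.

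\begin{lem}\label{moore}
We have $w_i(\tau)\equiv\langle b,a^{(i)}\rangle+w_i(t')$ modulo $\fm J'$. For any $j\ge0$, the coefficients of $b,w_0(t'),\dots,w_{j-1}(t')$ in the congruences with $0\le i<d+j$ form an invertible matrix.
\end{lem}
\begin{proof}
The omitted term is zero for $i=0$, and it is $\langle a,b^{(i)}\rangle\in\fm J'$ for $i>0$. The matrix is block triangular. Its diagonal blocks are the identity and the Moore matrix of $a^{(j)},\dots,a^{(j+d-1)}$.
\end{proof}

\subsection{The ideal of twists}

\begin{lem}\label{ideal}
Assume that $E$ has dimension $n$ and Witt index $d<n/2$. Then the ideal $(w_0,\dots,w_{n-d-1})$ of the ring of polynomials on $E$ contains all $w_i$. Its zero set is the union of the totally isotropic $\FF_p$-subspaces.
\end{lem}
\begin{proof}
At a common zero $t$, the first $n-d>n/2$ twists span a totally isotropic subspace. So they are dependent, and their span is defined over $\FF_p$. This proves the second claim. It also shows that the ideal is a complete intersection, so it has no embedded primes. Thus it suffices to prove the first claim at the generic point of a maximal totally isotropic subspace $U$.

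There $E'$ is anisotropic of dimension $j\in\{1,2\}$. If $j=1$, then $w_0(t')$ divides all $w_i(t')$. If $j=2$, then $w_0(t'),w_1(t')$ is a regular sequence of binary forms of degrees $2$ and $p+1$, so its ideal contains all forms of degree at least $p+2$. In both cases $w_i(t')\in\fm J'$ for $i\ge j$. By Lemma~\ref{moore}, the first $d+j=n-d$ forms $w_i$ generate $J'$, which contains all the others.
\end{proof}

\begin{cor}\label{idealcor}
Let $E$ be non-split of dimension $2e$, and let $\lambda$ be a non-zero linear form on $E$. Then $w_i\in(w_0,\dots,w_e)$ for $i>e$, and $w_e\in(\lambda,w_0,\dots,w_{e-1})$. In both cases the coefficients can be chosen without constant terms.
\end{cor}
\begin{proof}
The first claim is Lemma~\ref{ideal} with $(n,d)=(2e,e-1)$. The hyperplane $\lambda=0$ modulo its radical has $(n,d)$ equal to $(2e-1,e-1)$ or $(2e-2,e-2)$. In both cases $n-d=e$, which gives the second claim. The last one follows by homogeneity.
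\end{proof}

\end{document}
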